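# Gromov's codimension-two conjecture for mean convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that every domain $X\subset\mathbb R^n$ whose boundary has mean curvature at least $n-1$ admits a continuous self-map with $(n-2)$-dimensional image that moves points by at most a constant $c_n$. We prove the conjecture in every dimension, with $c_n=5/4$ for $n\ge5$. For maps $X\to\mathbb R^n$ and $n\ge4$ we obtain the optimal constant $1$, and the optimal dependence on the inradius. We also prove a version in every codimension for uniformly $p$-convex domains. The main tool is a local, quantitative Frankel theorem.

## 1. Introduction

A *domain* is a connected closed subset $X\subsetneq\mathbb R^n$ that is a smooth $n$-dimensional submanifold with boundary. It may be unbounded, and no upper curvature bound is assumed. The principal curvatures of $\partial X$ are $\kappa_1\le\dots\le\kappa_{n-1}$, equal to $1$ for the unit ball, and $H=\sum\kappa_i$. All distances are Euclidean. A *$k$-polyhedron* is a subcomplex of dimension at most $k$ of a locally finite rectilinear triangulation of an open subset of $\mathbb R^n$.

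**Conjecture** (Gromov [6, Conjecture 2 in the arXiv version]). *If $H\ge n-1$, there is a continuous map $R:X\to X$ whose image has topological dimension at most $n-2$, with $|R(x)-x|\le c_n$ for all $x$.*

Gromov adds that the best expected constant is $c_n=1$.

### Previous results

* Kasue [8] and Li [9] proved that $\mathrm{Ric}\ge0$ and $H\ge n-1$ force the inradius to be at most $1$. This accounts for one of the two dimensions.
* Sha [12] and Wu [14] showed that compact strictly $p$-convex domains have the homotopy type of $(p-1)$-complexes. These results give no metric control.
* Gromov [6] proved a sharp bound for the filling radius in $\mathbb R^n$ of connected $(n-2)$-submanifolds that bound in $\partial X$.
* For $n=3$ and $H\ge1$, Wang and Zhu [13] found a Morse function on $X$ whose level components have intrinsic diameter less than $49$. This bounds the Urysohn $1$-width.
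* Ge [4] and Xue [15] proved Frankel-type theorems for unbounded mean convex domains with disconnected boundary.
* Recent preprints of OpenAI [10] bound the Urysohn $(n-2)$-width of complete manifolds with uniformly positive scalar curvature, pointwise or spectral, by an unspecified constant depending on $n$.

The last result is related to our problem by doubling, so we do not claim a bare dimension-dependent bound on the Urysohn $(n-2)$-width as new. Such a bound gives a map to an abstract complex. It provides neither a map back into $X$ nor a sharp or dimension-free constant.

### New results

**Theorem 1.** *Let $n\ge3$ and $H\ge n-1$. There is a continuous map $R:X\to X$, homotopic to the identity, with image in an $(n-2)$-polyhedron and $|R(x)-x|\le c_n$. Here $c_n=5/4$ for $n\ge5$, $c_4=5/2$, and $c_3$ is an absolute constant.*

For $n=2$ the domain is convex and lies in a unit disc, so a constant map works. Thus the conjecture holds, with a constant independent of $n$.

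**Theorem 2.** *Let $n\ge4$ and $H\ge n-1$. There is a continuous map $R:X\to\mathbb R^n$ with image in an $(n-2)$-polyhedron and*
$$|R(x)-x|\le1 .$$
*If $X$ has inradius $\rho$, then for each $\varepsilon>0$ there is such a map with $|R(x)-x|\le\sqrt{\rho(2-\rho)}+\varepsilon$. Both bounds are optimal.*

**Theorem 3.** *Let $1\le p\le n-1$ and suppose $\kappa_1+\dots+\kappa_p\ge p$ on $\partial X$. There is a continuous map $R:X\to X$, homotopic to the identity, with image in a $(p-1)$-polyhedron and $|R(x)-x|\le C(n)$.*

**Theorem 4.** *Let $H\ge m+\varepsilon$, where $m\in\{0,\dots,n-2\}$ and $\varepsilon>0$. The set of points of $X$ at distance at least $1$ from $\partial X$ admits a continuous map to an $(n-2-m)$-polyhedron in $X$ that moves points by at most $C(n)/\varepsilon$.*

Bounds of the kind in Theorem 4 were proposed by Gromov [5].

Two refinements are **not** proved here. We do not decide whether the constant for *self*-maps is exactly $1$; for $n\ge5$ it lies in $[1,5/4]$. We also do not prove Theorem 2 for $n=3$.

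### Method

Li [9] uses the second variation of geodesics ending on the boundary in two ways. Linear test fields bound the inradius, and Frankel's argument [3] shows that the boundary is connected. We combine the two, applying linear test fields to two shortest segments from the same point. Their frames are matched by a reflection, as in two-point maximum principles such as Andrews's [1].

The result is that the boundary is connected *locally*, at the sharp scale. This lets us push a fine graph out of $X$, and the complement of that graph retracts to an $(n-2)$-skeleton. Section 5 also uses the idea of Bing's radial engulfing [2]. Section 6 uses $p$-plurisubharmonic functions [7, 12, 14].

## 2. Preliminaries

Write $X^\circ$ for the interior of $X$, and put
$$\Omega=\mathbb R^n\setminus X,\qquad d=\operatorname{dist}(\cdot,\Omega),\qquad r=1-d,\qquad I=[0,1].$$
Let $N(x)$ be the compact set of points of $\overline\Omega$ nearest to $x$. The relation $a\in N(x)$ is closed.

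For $x\in X$ and $a\in N(x)$, call the segment $[x,a]\subset X$ an *exit* from $x$. Every point of it other than $x$ has $a$ as its only nearest point.

**Second variation.** Let $x\in X^\circ$, $a\in N(x)$, $d=d(x)$ and $\nu=(a-x)/d$. Write $v^T$ for the projection of $v$ to $\nu^\perp$. Near $a$, the boundary is parametrized by
$$a(w)=a+w-\big(\tfrac12\mathrm{II}(w,w)+O(|w|^3)\big)\nu,\qquad w\in\nu^\perp .$$
Therefore
$$|a(w)-(x+v)|=d-\langle v,\nu\rangle-\tfrac12\mathrm{II}(w,w)+\frac{|w-v^T|^2}{2d}+O(|v|^3+|w|^3).\tag{1}$$
Taking $v=0$ gives
$$\kappa_i(a)\le 1/d(x)\quad\text{for all }i.\tag{2}$$

In particular, $H\ge n-1$ implies $d\le1$. If also $d(y)=1$ for some $y$, the strong maximum principle shows that $\partial X\cap\partial B(y,1)$ is open and closed in the sphere. Then $X$ is a unit ball, as in [9], and the constant map to its centre satisfies Theorems 1 and 2.

**In Sections 3–5 we assume $H\ge n-1$ and $d<1$ everywhere.**

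**Dual skeleta.** Let $T$ triangulate an open set $U\subset\mathbb R^n$. The *dual $(n-p)$-skeleton* $\Gamma$ consists of the simplices of the barycentric subdivision that miss $T^{(p-1)}$. It is closed in $U$ and has dimension $n-p$. Each simplex of the subdivision is the join of a face in $T^{(p-1)}$ and a face in $\Gamma$. Sliding along the join lines gives a deformation retraction
$$\pi:U\setminus\Gamma\to T^{(p-1)}$$
that moves each point within a simplex of $T$.

**A collar.** Given $\varepsilon>0$, choose a smooth function $0<e<\varepsilon$ on $\partial X$. Take it so small that the points $a-t\nu(a)$ with $0\le t<2e(a)$ form a collar and have unique nearest point $a$. Put
$$O=\{a-t\nu(a):0<t<e(a)\},\qquad X_0=X^\circ\setminus O .$$
Then $X_0$ is closed in $\mathbb R^n$. There is a deformation retraction $j:X\to X_0$ that moves points by less than $\varepsilon$.

**Path spaces.** The space of paths in $X$ ending on $\partial X$, with the uniform topology, is locally path connected. So are its subspaces of paths starting at a given point, or starting on $\partial X$. To see this, join nearby paths along short geodesics of an auxiliary metric that is a product near $\partial X$. Consequently, path components of open subsets of these spaces are open.

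## 3. A local Frankel theorem

For $z\in\mathbb R^n$ and $0<c<1$, define on $X$
$$F(x)=F_z(x)=r(x)^2-c|x-z|^2 .$$
Along an exit, the derivative of $F$ is at least $2r-2c|x-z|$, which is positive wherever $F>0$. Hence $F$ increases along every exit from a point where $F>0$.

**Lemma 5.** *Let $W\subset X$. Suppose that for each $x\in W$ we are given an equivalence relation $\sim_x$ on $N(x)$, and that the truth of $a\sim_xb$ is locally constant on*
$$\{(x,a,b):x\in W,\ a,b\in N(x)\}.$$
*Let $\Sigma\subset X^\circ$ be the set of $x\in W$ for which $N(x)$ has more than one class. Then $\Sigma$ is closed in $W$. Moreover, $F|_\Sigma$ has no local maximum at an interior point of $W$ where $F>0$.*

*Proof.* A sequence of inequivalent triples whose first entries converge in $W$ subconverges to an inequivalent triple. So $\Sigma$ is closed in $W$.

Let $x\in\Sigma$ be an interior point of $W$ with $F(x)>0$. Split $N(x)$ into one class and the union of the other classes. Both parts are compact, by local constancy. Choose disjoint compact neighbourhoods $A_1,A_2\subset\partial X$ of the two parts, and put
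$$d_i=\operatorname{dist}(\cdot,A_i),\qquad F_i=(1-d_i)^2-c|\cdot-z|^2 .$$
For $x'$ near $x$, compactness shows that $N(x')\subset A_1\cup A_2$ and that no point of $N(x')\cap A_1$ is equivalent to a point of $N(x')\cap A_2$. Thus, near $x$,
$$d_1(x')=d_2(x')\ \Longrightarrow\ x'\in\Sigma\ \text{ and }\ F(x')=F_1(x')=F_2(x').\tag{3}$$

*Step 1: there are points $x_k\to x$ at which both $F_1$ and $F_2$ exceed $F(x)$.*

Pick $a_i\in N(x)\cap A_i$, with outer normals $\nu_1\ne\nu_2$, and write $r=r(x)>0$. Apply (1) at $a_i$ with $w=v^{T_i}/r$. This gives
$$1-d_i(x+v)\ge r+\langle v,\nu_i\rangle+\frac{\mathrm{II}_i(v^{T_i},v^{T_i})-d\,|v^{T_i}|^2}{2r^2}+O(|v|^3).$$
Square this and use $r+d=1$. We obtain
$$F_i(x+v)\ge F(x)+2\langle q_i,v\rangle+Q_i(v)+O(|v|^3),\tag{4}$$
where
$$q_i=r\nu_i-c(x-z),\qquad Q_i(v)=(1-c)|v|^2+\frac{\mathrm{II}_i(v^{T_i},v^{T_i})-|v^{T_i}|^2}{r}.$$

If $0\notin[q_1,q_2]$, some vector has positive inner product with both $q_i$, and Step 1 follows. So suppose that $\lambda q_1+(1-\lambda)q_2=0$ with $\lambda\in[0,1]$. Both $q_i$ are then multiples of $q_1-q_2=r(\nu_1-\nu_2)$, so they are orthogonal to the hyperplane $P=(\nu_1-\nu_2)^\perp$.

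On $P$ we have $\langle v,\nu_1\rangle=\langle v,\nu_2\rangle$, and hence $|v^{T_1}|^2=|v^{T_2}|^2$. This common quadratic form is positive definite, because $\nu_1\notin P$. Let $v_1,\dots,v_{n-1}$ be an orthonormal basis of $P$ for this form. It projects to an orthonormal basis of each of the two tangent spaces. Therefore
$$\sum_k Q_i(v_k)=(1-c)\sum_k|v_k|^2+\frac{H(a_i)-(n-1)}{r}>0\qquad(i=1,2).$$
So some $v\in P$ satisfies $\mu:=\lambda Q_1(v)+(1-\lambda)Q_2(v)>0$.

Since $q_1\ne q_2$, we can choose $u$ so that the two numbers $Q_i(v)+2\langle q_i,u\rangle$ are equal. Averaging them with weights $\lambda$ and $1-\lambda$ shows that their common value is $\mu$. By (4),
$$F_i(x+tv+t^2u)\ge F(x)+\mu t^2+O(t^3)\qquad(i=1,2).$$
This proves Step 1.

*Step 2: return to $\Sigma$.*

After passing to a subsequence and relabelling, we may assume $d_1(x_k)\le d_2(x_k)$. Let $b_k$ be a point of $A_2$ nearest to $x_k$. We may assume $b_k\to b\in N(x)\cap A_2$.

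Fix a small $s>0$, and move from $x_k$ a distance $s$ towards $b_k$. Along this segment $d_2$ decreases at unit rate, so $F_2$ increases, by the computation preceding the lemma. The endpoints converge to a point of $(x,b)$, whose only nearest boundary point is $b$. Hence $d_1>d_2$ at the endpoint when $k$ is large.

The segment therefore contains a point $x'$ with $d_1(x')=d_2(x')$. By (3), $x'\in\Sigma$ and $F(x')>F(x)$. Since $s$ can be arbitrarily small, $x$ is not a local maximum of $F|_\Sigma$. ∎

**Proposition 6.** *Let $0<s<F_z(x)$. Any two exits from $x$ are homotopic through paths from $x$ to $\partial X$ that lie in $W=\{F_z>s\}$. In particular, these paths lie in*
$$X\cap B\big(z,\sqrt{(1-s)/c}\,\big).$$

*Proof.* Exits from points of $W$ lie in $W$. For $x'\in W$, write $a\sim_{x'}b$ if $[x',a]$ and $[x',b]$ are homotopic in the stated sense.

This holds exactly when the arc $[a,x']\cup[x',b]$ can be deformed to a constant path through paths in $W$ with both ends on $\partial X$. Indeed, both conditions say that the arc is homotopic in $W$, with fixed ends, to a path in $\partial X$. Path components are open, so the relation is locally constant.

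The sets $\{F_z\ge s'\}$ with $s'>s$ are compact subsets of $W$. If $\Sigma$ were nonempty, $F_z$ would therefore attain its maximum on $\Sigma$, at a point of the open set $W\cap X^\circ$. This contradicts Lemma 5. The last assertion follows from $r\le1$. ∎

Take $z=x=y$, and let $s\uparrow r(y)^2$ and $c\uparrow1$. This gives the following statement, which is trivial for $y\in\overline\Omega$.

**Corollary 7.** *If $y\in\mathbb R^n$ and $\lambda>\sqrt{d(y)(2-d(y))}$, then $N(y)$ lies in one path component of $\overline\Omega\cap B(y,\lambda)$.*

## 4. Proof of Theorem 2

Let $n\ge4$, and let $L$ be a constant with $\sqrt{d(2-d)}<L$ at every point. We construct $R$ with $|R(x)-x|<L$. The choices $L=1$ and $L=\sqrt{\rho(2-\rho)}+\varepsilon$ give the two bounds.

Choose a continuous function $\lambda$ and a smooth function $s$ on $\mathbb R^n$ with
$$\sqrt{d(2-d)}<\lambda<L,\qquad \max_{\overline B(x,L)}\lambda\le s(x)<L .$$
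Put $\sigma(x)=\max_{\overline B(x,L)}s<L$. Take a triangulation $T$ of $\mathbb R^n$ so fine that every simplex containing a point $x$ has diameter less than $L-\sigma(x)$. Let $\Gamma$ be its dual $1$-skeleton.

*Step 1: a continuous map $g:\Gamma\to\Omega$ with $|g(y)-y|<\lambda(y)$.*

For $y\in\Gamma$, choose $\lambda_y$ with $\sqrt{d(y)(2-d(y))}<\lambda_y<\lambda(y)$. By Corollary 7, $N(y)$ lies in one path component $C_y$ of $\overline\Omega\cap B(y,\lambda_y)$. This component is open in $\overline\Omega$. So for all $y'$ in some neighbourhood $U_y$ of $y$,
$$N(y')\subset C_y\subset B(y',\lambda(y')).$$
Subdivide $\Gamma$ so that each edge lies in some $U_y$. Send each vertex $v$ to a point of $N(v)$, and send each edge to a path in the corresponding $C_y$. A sufficiently small outward push along a collar moves the image from $\overline\Omega$ into $\Omega$.

*Step 2: general position.*

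The conditions in Step 1 are open on each compact edge. After further subdivision we may thus assume that $g$ is linear on edges, and we may vary each vertex value within a small ball. Put
$$g_t(y)=(1-t)y+tg(y).$$

Consider four distinct vertices $v_0,\dots,v_3$. For $t>0$, the map sending $(g(v_0),\dots,g(v_3),t)$ to the $n\times3$ matrix with columns $g_t(v_i)-g_t(v_0)$ is a submersion. The matrices of rank less than $3$ have codimension $n-2\ge2$. Hence, for almost every choice of the four values, the points $g_t(v_i)$ are affinely independent for *all* $t\in(0,1]$.

There are only countably many quadruples of vertices. Choosing the vertex values independently at random, we can therefore make every $g_t$, $0\le t\le1$, injective.

*Step 3: an ambient flow.*

The set $Z=\{(g_t(y),t):y\in\Gamma,\ t\in I\}$ is closed in $\mathbb R^n\times I$. Define a vector field on it by
$$V(g_t(y),t)=g(y)-y .$$
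On a finite subgraph, each $g_t$ is injective and piecewise linear, hence bi-Lipschitz. The constants are uniform in $t$, by compactness of $I$ and the bound $\operatorname{Lip}(g_t-g_{t'})=O(|t-t'|)$. It follows that $V$ is locally Lipschitz on $Z$. Also $|V(x,t)|\le s(x)$ on $Z$.

Extend $V$ to a locally Lipschitz field on $\mathbb R^n\times I$, and multiply the extension by $\min(1,s/|V|)$. This does not change it on $Z$. Its flow $\Phi_t$ consists of homeomorphisms of $\mathbb R^n$, and $|\Phi_1(x')-x'|\le\sigma(x')$ for all $x'$. Uniqueness for ordinary differential equations gives $\Phi_t|_\Gamma=g_t$.

Thus $\Phi_1(\Gamma)\subset\Omega$, so $\Phi_1^{-1}(X)$ misses $\Gamma$. Define
$$R=\pi\circ\Phi_1^{-1}:X\to T^{(n-2)}.$$
For $x\in X$ and $x'=\Phi_1^{-1}(x)$,
$$|R(x)-x|\le|\pi(x')-x'|+|x'-x|<(L-\sigma(x'))+\sigma(x')=L .$$

*Optimality.* Suppose $X$ contains a closed flat $(n-1)$-disc of radius $a$, and $R$ moves every point of this disc by less than $a$. Compose $R$ with orthogonal projection to the plane of the disc. By degree theory, the image contains a neighbourhood of the centre. This is impossible if $R(X)$ lies in an $(n-2)$-polyhedron.

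The unit ball therefore requires the constant $1$. Next, the intersection of two unit balls with centres $2(1-\rho)$ apart has inradius $\rho$ and contains a disc of radius $\sqrt{\rho(2-\rho)}$. It is a Hausdorff limit of smooth convex bodies with all $\kappa_i\ge1$. So the second bound is also optimal. ∎

## 5. Proof of Theorem 1 for $n\ge4$

The straight tracks of Section 4 may leave $X$ and re-enter it. To obtain a self-map, we use tracks inside $X$ and control their diameters.

**Lemma 8.** *There is an absolute constant $D\in(1,5/4)$ with the following property. For $y\in X^\circ$, let $\mathcal P_y$ be the space of paths in $X$ from $y$ to $\partial X$ of diameter less than $D$. Then all exits from $y$ lie in one path component of $\mathcal P_y$.*

*Proof.* We first choose the constants. For $c\in(0,1]$, consider the compact set of pairs $(t_0,t)\in I^2$ satisfying
$$(1-t)^2\ge(1-t_0)^2+c\ell^2,\qquad\text{where }\ell=t_0+t.\tag{5}$$
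Put
$$b=\Big(\frac{t(2-t)}{c}+\frac{\ell^2}{25}\Big)^{1/2},$$
and let $D_c$ be the maximum of $\max\{2b,\ b+4\ell/5\}$ over this set.

Suppose $c=1$. Then (5) gives $\ell\le1$ and $(\ell-2t)(2-\ell)\ge\ell^2$. Hence
$$t\le\frac{\ell(1-\ell)}{2-\ell}\le\min\{3-2\sqrt2,\ \ell(1-\ell)\}.$$
Since $b^2\le2t+\ell^2/25$, we get $b^2\le6-4\sqrt2+\frac1{25}<(5/8)^2$. We also get
$$\Big(\frac54-\frac{4\ell}5\Big)^2-b^2\ge\frac{25}{16}-4\ell+\frac{13}5\ell^2>0,$$
because the last quadratic has discriminant $-1/4$. So $D_1<5/4$. By compactness, $\limsup_{c\uparrow1}D_c\le D_1$. Fix $c<1$ and $D$ with
$$\max\{D_c,\ c^{-1/2}\}<D<5/4 .$$

Now put $F=F_y$ and
$$W=\{x\in X:\ F(x)>0,\ |x-y|\le d(y)+d(x)\}.$$
For $x\in W$, the segment $[y,x]$ is covered by the closed inscribed balls centred at $y$ and $x$, so it lies in $X$. For $a\in N(x)$, the path $[y,x]\cup[x,a]$ has length at most $c^{-1/2}r(x)+d(x)<D$.

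Write $a\sim_xa'$ when the two corresponding paths lie in the same path component of $\mathcal P_y$. This relation is locally constant. Let $\Sigma$ be as in Lemma 5. We must show that $y\notin\Sigma$.

Suppose $y\in\Sigma$. The set $W\cap\{F\ge F(y)\}$ is compact, so $F$ attains its maximum on $\Sigma$ at some point $x$. By Lemma 5, $x$ is not interior to $W$. Hence $|x-y|=d(y)+d(x)$. The inequality $F(x)\ge F(y)$ is then (5), with $t_0=d(y)$ and $t=d(x)$.

Put $z=y+\frac45(x-y)$, so that $F_z(x)=(1-t)^2-c\ell^2/25>0$. By Proposition 6, for any $b'>b$, the exits from $x$ are homotopic through paths from $x$ to $\partial X$ in $X\cap B(z,b')$. Precede these paths by $[y,x]$. The resulting paths lie in $[y,z]\cup B(z,b')$, a set of diameter at most $\max\{2b',\,b'+4\ell/5\}$. This is less than $D$ when $b'$ is close to $b$. So $N(x)$ has only one class, a contradiction. ∎

**Lemma 9.** *Let $G\subset X^\circ$ be a locally finite polyhedral graph, and let $\varepsilon>0$. There is a homotopy $\Theta:G\times I\to X$ from the inclusion to a map into $\partial X$ whose tracks $\Theta(\{y\}\times I)$ have diameter less than $D+\varepsilon$. The track of each vertex is an exit.*

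*Proof.* For $y\in G$, choose an open ball $B_y\subset X^\circ$ about $y$ of diameter less than $\varepsilon$. Consider the paths in $X$ from $B_y$ to $\partial X$ of diameter less than $D$. By Lemma 8, the exits from $y$ lie in one path component $C_y$ of this space. Since $C_y$ is open, it contains all exits from all points of some neighbourhood $U_y\subset B_y$ of $y$.

Subdivide $G$ so that each edge lies in some $U_y$, and choose an exit from each vertex. Extend this choice over each edge to a continuous family $y'\mapsto\gamma_{y'}\in C_y$. The track of $y'$ is the segment $[y',\gamma_{y'}(0)]\subset B_y$ followed by $\gamma_{y'}$. ∎

We use PL general position and the following elementary engulfing lemma (see [11]).

**(E)** *Let $P'\subset P$ be closed subpolyhedra of an open set $U\subset\mathbb R^n$, and suppose $P$ collapses to $P'$ by finitely many elementary collapses. Let $O'\supset P'$ be open in $U$, and let $\mathcal N$ be a neighbourhood of the closure of $P\setminus P'$. Then there is an isotopy of $U$, supported in $\mathcal N$ and fixed on $P'$, whose final map $h$ satisfies $h(O')\supset P$.*

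Fix a small $\varepsilon>0$, and take $O$, $X_0$ and $j$ from Section 2. Triangulate $X^\circ$ with mesh less than $\varepsilon$, and let $\Gamma$ be the dual $1$-skeleton. We construct a homeomorphism $h$ of $X^\circ$, isotopic to the identity, with $h(O)\supset\Gamma$. Then $h(X_0)$ misses $\Gamma$, and we set
$$R=\pi\circ h\circ j:X\to X .$$
This map is homotopic to the identity and has image in the $(n-2)$-skeleton.

Let $G$ be the union of the edges of $\Gamma$ that meet $X_0$. It is locally finite in $\mathbb R^n$. Let $G'\subset O$ be the union of the remaining edges, and put $\mathcal V=G\cap G'$.

Apply Lemma 9 to $G$, and push the homotopy slightly into $X^\circ$ along the collar, keeping $G\times\{0\}$ fixed. Exits from points of $O$ stay in the collar. We thus obtain $\Theta:G\times I\to X^\circ$, with tracks of diameter less than $D+2\varepsilon$, such that
$$\Theta\big((G\times\{1\})\cup(\mathcal V\times I)\big)\subset O .$$

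Identify $G$ with $G\times\{0\}$, and extend $\Theta$ by the inclusion to the $2$-complex $Y=G'\cup(G\times I)$. The map $\Theta:Y\to X^\circ$ is proper. Put it in PL general position, keeping it fixed on $\Gamma$ and preserving the open conditions above. For a subgraph $A\subset G$, write
$$Y(A)=G'\cup(G\times\{1\})\cup\big((\mathcal V\cup A)\times I\big).$$
Then $\Theta(Y(\emptyset))\subset O$ and $Y(G)=Y$.

**The case $n\ge5$.** Here general position makes $\Theta$ an embedding. Subdivide $G$ finely and write $G=G_0\cup G_1$. The subgraph $G_0$ consists of small disjoint closed stars about the vertices, and $G_1$ consists of the remaining closed middle arcs.

For the components $C$ of $G_0$ and of $G_1$, choose a locally finite family of neighbourhoods $\mathcal N_C$ of $\Theta(C\times I)$ with these properties:

* $\mathcal N_C\cap\mathcal N_{C'}=\emptyset$ if $C\cap C'=\emptyset$;
* $\operatorname{diam}(\mathcal N_C\cup\mathcal N_{C'})<D+3\varepsilon$ if $C\cap C'\ne\emptyset$.

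The second property can be arranged by uniform continuity of $\Theta$ over each edge, provided the subdivision is fine enough.

For each component $C$ of $G_0$, the cylinder $C\times I$ collapses to its intersection with $Y(\emptyset)$. Apply (E) in the disjoint sets $\mathcal N_C$. This gives $h_0$ with $h_0(O)\supset\Theta(Y(G_0))$. The same argument for the components of $G_1$ gives $h_1$ with
$$h_1h_0(O)\supset\Theta(Y)\supset\Gamma .$$
By the two properties of the neighbourhoods, $h=h_1h_0$ moves points by less than $D+3\varepsilon$. Hence $|R(x)-x|<D+5\varepsilon<5/4$ for small $\varepsilon$.

**The case $n=4$.** Now the only singularities of $\Theta$ are a locally finite family of double points
$$\Theta(y_k,t_k)=\Theta(y_k',t_k'),$$
with $y_k,y_k'$ interior to edges of $G$ and $0<t_k,t_k'<1$. Precompose $\Theta$ with a small PL homeomorphism supported near these preimages, so that all the points $y_k,y_k'$ become distinct.

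Let $G_2$ be a union of short disjoint closed arcs about the points $y_k'$, containing no vertex of $G$ and no $y_k$. Decompose the closure of $G\setminus G_2$ as $G_0\cup G_1$, as before. Since $\Theta$ embeds $Y(G_0\cup G_1)$, the previous construction applies to it. We obtain $h_1h_0$, moving points by less than $D+3\varepsilon$, with $h_1h_0(O)\supset\Theta(Y(G_0\cup G_1))$.

In particular, $h_1h_0(O)$ contains the image of
$$Y'=G'\cup\big((G_0\cup G_1)\times\{0\}\big)\cup(\partial G_2\times I)\cup(G_2\times\{1\}).$$
The map $\Theta$ also embeds $Y'\cup(G_2\times I)$, and each square of $G_2\times I$ collapses to its three sides in $Y'$. Apply (E) in disjoint neighbourhoods of the images of these squares, each of diameter less than $D+3\varepsilon$. This gives $h_2$ with $h_2h_1h_0(O)\supset\Gamma$.

With $h=h_2h_1h_0$, we get $|R(x)-x|<2D+8\varepsilon<5/2$ for small $\varepsilon$. ∎

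## 6. Dimension three and higher codimension

When $n=3$, moving strands of a graph can collide, so we need a different argument. It applies in every codimension.

**Proposition 10.** *Let $X$ be a domain, $1\le p\le n-1$, $t\ge0$ and $U=\{d>t\}$. Suppose that $\kappa_1+\dots+\kappa_p\ge p$ on $N(x)$ for every $x\in U$. Let $\Gamma$ be the dual $(n-p)$-skeleton of a triangulation of $U$, and let $Z\subset U$ be closed in $\mathbb R^n$. Then there is a diffeomorphism $h$ of $U$, isotopic to the identity and moving points by at most $C(n)$, with $h(\Gamma)\cap Z=\emptyset$.*

*Proof.* Put $\delta=d-t$. By (2), $0<\delta\le d\le1$ on $U$.

Call a locally semiconvex function $f$ *$p$-psh* if at every point it admits a bound
$$f(x+v)\ge f(x)+\langle q,v\rangle+\tfrac12Q(v,v)+o(|v|^2)$$
with $\operatorname{tr}_PQ\ge0$ for all $p$-planes $P$. Call it *strictly* $p$-psh if we can always take $\operatorname{tr}_PQ\ge1$.

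Sums of $p$-psh functions are $p$-psh, and so are smooth convex nondecreasing functions of them. Mollification preserves both trace bounds. To see this, apply Fatou's lemma to the sum of the second difference quotients along an orthonormal basis of $P$. These quotients are locally bounded below, by semiconvexity.

*Step 1: localized $p$-psh functions.*

Let $\eta:\mathbb R^n\to[0,1]$ be smooth, with $|\nabla\eta|\le\frac1{10}$ and $\|\nabla^2\eta\|\le\frac1{10}$. Put
$$f=(\eta^2/\delta)^{4p}.$$
This function is locally semiconvex on $U$, since $d$ is locally semiconcave there. We claim that it satisfies the $p$-psh inequality wherever $\eta^2\ge\delta/2$.

Fix such a point $x$ and some $a\in N(x)$. In (1), let $w$ be the projection of $v$ to the span of the principal directions with $\kappa_i\ge-1/d$. This gives
$$\delta(x+v)\le\delta-\langle v,\nu\rangle-\tfrac12S(v,v)+O(|v|^3),$$
where $S(\nu,\cdot)=0$ and $S$ has eigenvalues $\max(\kappa_i,-1/d)$ on $\nu^\perp$. Thus $S\ge-1/\delta$, and $S$ has trace at least $p$ on each $p$-plane in $\nu^\perp$.

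Any $p$-plane $P$ is spanned by a $(p-1)$-plane $P'\subset\nu^\perp$ and a vector $\sqrt{1-s^2}\,e+s\nu$, where $e$ is a unit vector orthogonal to $P'$ and $\nu$. Hence
$$\operatorname{tr}_PS=(1-s^2)\operatorname{tr}_{P'\oplus\mathbb Re}S+s^2\operatorname{tr}_{P'}S\ \ge\ p-\frac{2ps^2}{\delta}.$$

The function $\log(\eta^2/\delta)$ has a second-order lower bound at $x$ with
$$q=\frac\nu\delta+\frac{2\nabla\eta}\eta,\qquad Q=\frac S\delta+\frac{\nu\otimes\nu}{\delta^2}+\frac{2\nabla^2\eta}\eta-\frac{2\nabla\eta\otimes\nabla\eta}{\eta^2}.$$
The projection $q^P$ of $q$ to $P$ satisfies $|q^P|^2\ge s^2/(2\delta^2)-4|\nabla\eta|^2/\eta^2$. Using $\eta^{-1}\le\eta^{-2}\le2/\delta$, we find
$$\operatorname{tr}_PQ+4p|q^P|^2\ \ge\ \frac p\delta-\frac{2p\|\nabla^2\eta\|}\eta-\frac{(16p+2)|\nabla\eta|^2}{\eta^2}\ \ge\ \frac p\delta\,(1-0.4-0.36)>0 .$$
The corresponding trace for $f$ is $4pf$ times the left side, which proves the claim. Taking $\eta\equiv1$ in the first inequality also shows that $\delta^{-4p}$ is strictly $p$-psh.

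*Step 2: shifted grids.*

For $i=0,\dots,n$, let grid $i$ be the division of $\mathbb R^n$ into cubes by the walls
$$x_k\in\Lambda\big(i+(n+1)\mathbb Z\big),\qquad k=1,\dots,n.$$
For $\Lambda=\Lambda(n)$ large, there are functions $\eta_i$ as in Step 1 that vanish near the walls of grid $i$ and equal $1$ at distance at least $\Lambda/2$ from them. They are obtained by rescaling fixed periodic functions.

Each of the $n$ coordinates of a point is at distance less than $\Lambda/2$ from the wall values of at most one grid. So at every point, some $\eta_i$ equals $1$.

Choose a smooth convex nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1/2]$ and $\chi(1)=1$. By Step 1, the functions
$$g_i=\chi\big((\eta_i^2/\delta)^{4p}\big)$$
are $p$-psh on $U$. Put
$$U_i=\{x\in U:\ g_k(x)<1\text{ for all }k<i\}.$$
Then $U_0=U$. Also $U_{n+1}=\emptyset$, because $\delta\le1$.

We prove the following statement by downward induction on $i$.

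> $(*_i)$ For every $Z\subset U_i$ that is closed in $\mathbb R^n$, there are diffeomorphisms $h_i,\dots,h_n$ of $U$ with $h_i\cdots h_n(\Gamma)\cap Z=\emptyset$. Each $h_k$ is isotopic to the identity and keeps every point in its cube of grid $k$.

The statement $(*_{n+1})$ is vacuous. The statement $(*_0)$ proves the proposition, with $C(n)=(n+1)^2\sqrt n\,\Lambda$.

*Step 3: $(*_{i+1})$ implies $(*_i)$.*

The function
$$b=\delta^{-4p}+\sum_{k<i}\frac1{1-g_k}$$
is strictly $p$-psh on $U_i$, and its sublevel sets are closed in $\mathbb R^n$. For each closed cube $J$ of grid $i$, choose $\beta_J$ with $b<\beta_J-2$ on $Z\cap J$. Put
$$K_J=J\cap\{b\le\beta_J+2\},\qquad Z'=\bigcup_J\big(K_J\cap\{g_i\le\tfrac12\}\big).$$
The set $Z'$ is closed in $\mathbb R^n$ and lies in $U_{i+1}$. By induction, some $\Gamma_1=h_{i+1}\cdots h_n(\Gamma)$ misses $Z'$. We now move $\Gamma_1$ off $Z$, working in each cube separately.

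Mollify $b$ and $g_i$ near the compact set $K_J$, with errors less than $1/4$. We obtain a smooth strictly $p$-psh function $\tilde b$ and a smooth $p$-psh function $\tilde g\ge0$ that vanishes near $\partial J$. Choose a regular value $\beta$ of $\tilde b$ with $|\beta-\beta_J|<1/4$. On the open set
$$\mathcal D_J=\{x\in K_J:\ b<\beta_J+2,\ \tilde g>0\},$$
define
$$\tau=\frac{\beta-\tilde b}{\tilde g}.$$

There is $\sigma>0$ with $\tau\ge2\sigma$ on $Z\cap\mathcal D_J$. Since $\Gamma_1$ misses $Z'$, we have $\tilde g>1/4$ on $\Gamma_1\cap K_J$. Therefore
$$\Gamma_1\cap\{\tau\ge0\}=\Gamma_1\cap K_J\cap\{\tilde b\le\beta\}$$
is a compact subset of $\mathcal D_J$. Choose $M>\sigma$ larger than all values of $\tau$ on it, and let $\mathcal S=\{0\le\tau\le M\}$.

The closure of $\mathcal S$ in $\mathbb R^n$ adds only points of the compact set
$$E=K_J\cap\{\tilde g=0,\ \tilde b=\beta\}.$$
Give $\mathcal D_J$ the metric $\tilde g^{-2}dx^2$. Since $\tilde g$ is Lipschitz, $\mathcal S$ is complete in this metric. The gradient of $\tau$ has length $|\nabla\tilde b+\tau\nabla\tilde g|$. This length is bounded on $\mathcal S$. It is also bounded away from zero on $\mathcal S$ near $E$, because $\nabla\tilde g=0$ and $\nabla\tilde b\ne0$ on $E$. So $\tau$ satisfies the Palais–Smale condition on $\mathcal S$, and its critical set there is compact.

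At a critical point in $\mathcal S$,
$$\nabla^2\tau=-\frac{\nabla^2\tilde b+\tau\nabla^2\tilde g}{\tilde g}.$$
This form has negative trace on every $p$-plane, so it has at most $p-1$ nonnegative eigenvalues. Make a $C^2$-small, compactly supported perturbation so that $\tau$ is Morse on $\mathcal S$. The eigenvalue bound and the compactness properties persist, and $\tau>\sigma$ on $Z\cap\mathcal D_J$.

For the downward gradient flow, the stable manifolds of these finitely many critical points have dimension at most $p-1$. The set $\Gamma_1$ is a locally finite union of smooth simplices of dimension at most $n-p$. Since $(p-1)+(n-p)<n$, a small compactly supported isotopy of $\mathcal D_J$ makes $\Gamma_1\cap\{\tau\ge\sigma\}$ disjoint from the stable manifolds.

Each point of this compact set then flows into $\{\tau<\sigma\}$, and by compactness the time needed is bounded. Cut off the vector field outside a neighbourhood of the compact set swept out. The function $\tau$ is still nonincreasing along the resulting flow. We obtain a compactly supported isotopy of $\mathcal D_J$ that carries $\Gamma_1\cap\mathcal D_J$ into $\{\tau<\sigma\}$, and hence off $Z$.

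Combining these isotopies over all cubes gives $h_i$. A point of $Z$ outside every $\mathcal D_J$ satisfies $g_i<1/4$, so it lies in $Z'$. Such a point is not in $\Gamma_1$ and is fixed by $h_i$. Hence $h_i(\Gamma_1)\cap Z=\emptyset$. ∎

**Proof of Theorem 3.** Apply Proposition 10 with $t=0$, $Z=X_0$ and a triangulation of small mesh. Set $R=\pi\circ h^{-1}\circ j$. ∎

The case $n=3$, $p=2$ of Theorem 3 completes the proof of Theorem 1.

**Proof of Theorem 4.** Put $p=n-1-m$, and choose $t\in(0,1)$ with $m/t\le m+\varepsilon/2$. If $d(x)>t$, then (2) gives
$$\kappa_1+\dots+\kappa_p\ \ge\ H-m/t\ \ge\ \varepsilon/2\qquad\text{on }N(x).$$
Rescale all lengths by the factor $\varepsilon/(2p)$. Proposition 10 then applies to the rescaled copies of $U=\{d>t\}$ and $Z=\{d\ge1\}$. For a triangulation of small mesh, the map $\pi\circ h^{-1}|_Z$, scaled back, has the required properties. ∎
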